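# Unconditional uniqueness for Navier–Stokes in $L^\infty_tL^d_x$: true for $d=3$, false for $d=2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lions and Masmoudi proved that mild solutions of the Navier–Stokes equations are unique in $L^\infty_tL^d_x$ when $d\ge4$. We settle the two remaining dimensions. For $d=3$, every distributional solution in $L^\infty_tL^3_x$ is regular and unique, with no assumption of continuity in time or finite dissipation. The same holds in $L^\infty_tL^{3,q}_x$ for $q<\infty$. For $d=2$, uniqueness fails for every $L^2$ initial value, even in $C_tL^2_x$. It also fails in $C_tL^{2,q}_x$ for every $q>1$, which is sharp.

## 1. Introduction

We consider
$$\partial_tu-\Delta u+\operatorname{div}(u\otimes u)+\nabla p=0,\qquad \operatorname{div}u=0 .$$
A *weak solution* in a space-time open set is a divergence-free field $u\in L^2_{\rm loc}$ such that
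$$\iint u\cdot(\partial_t\phi+\Delta\phi)+u\otimes u:\nabla\phi=0\tag{1}$$
for all divergence-free $\phi\in C_c^\infty$. For the Cauchy problem, $\phi$ need not vanish at $t=0$, and $\int u_0\cdot\phi(0)$ is added to the left side. Nothing is assumed about $\nabla u$ or the pressure; such solutions are also called very weak. A solution is *mild* if
$$u(t)=e^{t\Delta}u_0-\int_0^te^{(t-\tau)\Delta}\mathbb P\operatorname{div}(u\otimes u)(\tau)\,d\tau ,$$
where $\mathbb P$ is the Leray projection.

### Previous results

Lions and Masmoudi [LM] proved uniqueness in $L^\infty_tL^d$ for $d\ge4$. Zhan [Z] lists uniqueness in $L^\infty_tL^3(\mathbb R^3)$, in $L^\infty_tL^2(\mathbb R^2)$ and in $C_tL^2(\mathbb R^2)$ as open.

**Dimension three.** Furioli, Lemarié-Rieusset and Terraneo [FLT] proved uniqueness in $C([0,T];L^3)$. Zhan [Z] removed continuity at $t=0$, but needs it at all positive times. Escauriaza, Seregin and Šverák [ESS] proved regularity of $L^\infty_tL^3$ solutions *in the energy class*, and Phuc [P] extended this to $L^{3,q}$, $q<\infty$. Outside the energy class, interior regularity is known for small $L^\infty_tL^{3,\infty}$ norm [LT] and for non-endpoint Serrin exponents [CGPS].

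**Dimension two.** Lemarié-Rieusset [LR] proved uniqueness in $C_tL^{2,1}(\mathbb T^2)$. Radu [R] treated $C_tL^{2,q}$, $1<q<2$, under an additional smoothing hypothesis. Cheskidov and Luo [CL] proved non-uniqueness in $C_tL^p(\mathbb T^2)$ for $p<2$. Fujii [F] found non-unique *stationary* $L^2$ solutions with a specially chosen external force.

### New results

Write $Q_r=B_r\times(-r^2,0)$, and $Q_r(z)$ for its translate by $z$.

**Theorem A.** Let $d=3$ and $3\le q<\infty$.

1. A weak solution in $Q_1$ with $\|u\|_{L^\infty(-1,0;L^{3,q}(B_1))}\le M$ satisfies $\|u\|_{L^\infty(Q_{1/4})}\le C(M,q)$.
2. For divergence-free $u_0\in L^{3,q}(\mathbb R^3)$ and $T<\infty$, there is at most one weak solution in $L^\infty(0,T;L^{3,q})$ with initial value $u_0$. It is mild. If its norm is at most $M$, then $\|u(t)\|_\infty\le C(M,q)\,t^{-1/2}$.
3. If $q=3$, this solution is Kato's solution, and it lies in $C([0,T];L^3)\cap L^5_{x,t}$.

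In particular, the smoothing estimates $t^{m+n/2}\partial_t^m\nabla^nu\in L^5_{x,t}$ of Dong and Du [DD] hold for every weak solution in $L^\infty(0,T;L^3)$.

**Theorem B.** Let $\Omega=\mathbb R^2$ or $\mathbb T^2=\mathbb R^2/\mathbb Z^2$. Let $U$ be the Leray solution with divergence-free initial value $u_0\in L^2(\Omega)$. Let $J=(t_1,t_2)$ with $0<t_1<t_2<\infty$, and let $V\in C_c^\infty(\Omega\times J)$ be divergence-free with zero spatial mean. For every $\varepsilon>0$ there is
$$v\in\bigcap_{q>1}C([0,\infty);L^{2,q}(\Omega)),\qquad v(t)=0\ \text{ for }t\notin J,\qquad \sup_t\|v(t)-V(t)\|_{L^{8/5}}\le\varepsilon,$$
such that $U+v$ is a weak and mild solution with initial value $u_0$.

Thus every $u_0\in L^2$ has infinitely many solutions in $C_tL^2$. The case $u_0=0$ shows that the theorem of [LR] fails for every $q>1$.

**A conflicting statement in the literature.** Uniqueness in $C_tL^2(\mathbb T^2)$ is quoted as known in [CL, Theorem 1.1], where it is attributed to [FLT]. Theorem B shows that this statement is false. The theorem of [FLT] concerns dimension three, and [Z] records the planar case as open. The non-uniqueness theorems of [CL] are not affected.

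### Method

Dong and Du [DD] split the Duhamel integral into a recent part and an old part, and in the old part they put all derivatives on the kernel. We apply a similar splitting to solutions that are not known to be regular, with the splitting time as a free parameter, as in Meyer [M].

For $d=3$, the splitting gives compactness without an energy inequality. We can therefore take a counterexample of minimal norm, in the spirit of [KM, GKP]. Minimality forces it to be regular at every time at which it is nonzero, and this leads to a contradiction.

For $d=2$, the splitting gives scale-invariant bounds for the flow driven by a small moving stress. We use this flow in a convex integration scheme [DS, BV]. Moving blocks that act one at a time also appear in [CL, BCK]. The new feature is that viscosity is a leading term, and each step only reduces the error from $s$ to $s-cs^2$. The increments then have size $1/n$, so they are square summable but not summable.

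## 2. Dimension three

Let $d_f(\lambda)=|\{|f|>\lambda\}|$ and $\|f\|_{p,\infty}=\sup_\lambda\lambda\, d_f(\lambda)^{1/p}$. For $p>1$ this is equivalent to a norm. Put $X_p=L^\infty_tL^{p,\infty}_x$. Functions are extended by zero outside their domain. Define
$$\mathcal KF(t)=\int_0^\infty\Gamma_\tau*F(t-\tau)\,d\tau ,$$
where $\Gamma_\tau$ is the kernel of $-e^{\tau\Delta}\mathbb P\operatorname{div}$. The standard bound $|\nabla^j\Gamma_\tau(x)|\le C_j(|x|+\sqrt\tau)^{-4-j}$ gives
$$\|\Gamma_\tau\|_1\le C\tau^{-1/2},\qquad\|\nabla^j\Gamma_\tau\|_{L^{p',1}}\le C\tau^{-(1+j+3/p)/2}\quad(1<p<\infty).\tag{2}$$
The field $y=\mathcal KF$ is divergence-free and solves $(\partial_t-\Delta)y=-\mathbb P\operatorname{div}F$.

We use one deep result, which rests on backward uniqueness. It is a special case of Albritton–Barker [AB, Theorem 4.1].

**Theorem AB.** Let $v$ be a mild solution on $\mathbb R^3\times(-\infty,0]$ that is bounded on every $\mathbb R^3\times[-T,0]$ and satisfies $\sup_t\|v(t)\|_{3,\infty}<\infty$. If $\lambda v(\lambda\,\cdot,0)\to0$ in distributions as $\lambda\to\infty$, then $v=0$.

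### 2.1. Splitting and compactness

Let $1<p<3$, $F\in X_p$ and $r>0$. Write $\mathcal KF=a_r+b_r$, where $a_r$ is the integral over $\tau<r^2$ and $b_r$ is the integral over $\tau>r^2$. By (2), for every $t$,
$$\|a_r(t)\|_{p,\infty}\le Cr\|F\|_{X_p},\qquad\|\nabla^jb_r(t)\|_\infty\le Cr^{1-j-3/p}\|F\|_{X_p}.\tag{3}$$
Given $\lambda$, choose $r$ so that the bound for $b_r$ equals $\lambda/2$. Then $d_{\mathcal KF(t)}(\lambda)\le d_{a_r(t)}(\lambda/2)\le Cr^3$. This is Meyer's estimate
$$\|\mathcal KF(t)\|_{p^*,\infty}\le C\|F\|_{X_p},\qquad 1/p^*=1/p-1/3.\tag{4}$$

**Lemma 1.** Let $(F_n)$ be bounded in $X_{3/2}$, and let $y_n=\mathcal KF_n$.

(a) Each $y_n$ lies in $C(\mathbb R;L^2_{\rm loc})$. A subsequence converges in $L^2_{\rm loc}$, locally uniformly in $t$.

(b) Suppose $A_n\subset\{x:|y_n(x,t_n)|>\lambda_n\}$ and $\inf_n\lambda_n^3|A_n|>0$. Then there are $x_n\in A_n$ such that a subsequence of
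$$\lambda_n^{-1}y_n(x_n+x/\lambda_n,\ t_n+t/\lambda_n^2)\tag{5}$$
converges, as in (a), to a limit $v$ with $v(0)\ne0$.

*Proof.* Let $\psi_\rho$ be a standard spatial mollifier. Apply (3) with $p=3/2$, $j=1$ and $r=\rho^{1/3}$. Uniformly in $n$ and $t$, we get
$$y_n-\psi_\rho*y_n=\alpha+\beta,\qquad\|\alpha(t)\|_{3/2,\infty}+\|\beta(t)\|_\infty\le C\rho^{1/3}.\tag{6}$$
By (4), $y_n(t)$ is bounded in $L^{3,\infty}$. Interpolating, $\psi_\rho*y_n(t)\to y_n(t)$ in $L^2_{\rm loc}$ as $\rho\to0$, uniformly in $n$ and $t$.

For fixed $\rho$, the functions $\psi_\rho*y_n$ are continuous, since $\int_0^\infty\|\psi_\rho*\Gamma_\tau\|_{L^{3,1}}d\tau<\infty$. They are uniformly bounded and uniformly Lipschitz in $(x,t)$, by (4) and the identity
$$\partial_t(\psi_\rho*y_n)=\Delta\psi_\rho*y_n-\mathbb P\operatorname{div}(\psi_\rho*F_n).$$
The Arzelà–Ascoli theorem gives (a).

For (b), scale invariance lets us take $\lambda_n=1$ and $t_n=0$. By (6), there is $\rho$ independent of $n$ such that
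$$|\{|y_n(0)-\psi_\rho*y_n(0)|>1/2\}|<|A_n|.$$
Hence $|\psi_\rho*y_n(x_n,0)|\ge1/2$ for some $x_n\in A_n$. Apply (a) to the translates. The limit satisfies $|\psi_\rho*v(0,0)|\ge1/2$. ∎

### 2.2. Local estimates

Suppose $h$ is divergence-free and satisfies (1) in $Q_r$ without the nonlinear term. Then
$$\|h\|_{L^\infty(Q_{3r/4})}\le Cr^{-1}\|h\mathbf 1_{Q_r}\|_{X_3}.\tag{7}$$
To see this, take $r=1$. The distribution $\omega=\operatorname{curl}h$ solves the heat equation, so $|\nabla\omega|\le C\|h\|_{L^1(Q_1)}$ on $Q_{7/8}$. For a.e. $t$ we have $-\Delta h=\operatorname{curl}\omega$, and the interior elliptic estimate gives (7). Letting $r\to\infty$ shows that such an $h\in X_3$ on $\mathbb R^3\times(-\infty,T)$ must vanish.

Now let $u$ be a weak solution in $Q_1$ with $\tilde u=u\mathbf 1_{Q_1}\in X_3$. By (4) and (7),
$$u=\mathcal K(\tilde u\otimes\tilde u)+h,\qquad\|h\|_{L^\infty(Q_{3/4})}\le C(\|\tilde u\|_{X_3}+\|\tilde u\|_{X_3}^2).\tag{8}$$

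The next lemma is a version of the criterion of [LT] with no hypothesis on the pressure.

**Lemma 2.** There is $\varepsilon_0>0$ such that every weak solution in $Q_1$ with $\|\tilde u\|_{X_3}\le\varepsilon_0$ satisfies $|u|\le C$ on $Q_{1/4}$.

*Proof.* We work in $t<0$. Let $\chi$ be a smooth cutoff that equals $1$ on $Q_{1/2}$ and vanishes outside $Q_{3/4}$. By (8), $z=\chi u$ satisfies
$$z=\mathcal K(\tilde u\otimes z)+g,\qquad g=\chi h+[\chi,\mathcal K](\tilde u\otimes\tilde u).$$
The kernel of the commutator is bounded by $C\min(\varrho^{-3},\varrho^{-4})$, where $\varrho=|x|+\sqrt\tau$. The $L^{24/11}_x$ norm of this bound is at most $C\min(\tau^{-13/16},\tau^{-21/16})$, which is integrable in $\tau$. Young's inequality gives $\|g\|_{X_8}\le C$. Also $g\in X_3$, by (4).

By Hölder's inequality and (4) with $p=3/2$ and $p=24/11$, the map $z\mapsto\mathcal K(\tilde u\otimes z)$ has norm $O(\varepsilon_0)$ on both $X_3$ and $X_8$. For small $\varepsilon_0$, the Neumann series for $z$ converges in both spaces, so $\|z\|_{X_8}\le C$.

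Now use (8), rescaled to $Q_{1/2}$. There $u\otimes u$ is bounded in $X_4$, and $\|\Gamma_\tau\|_{L^{4/3,1}}\le C\tau^{-7/8}$ is integrable near $0$. Both terms in (8) are therefore bounded on $Q_{1/4}$. ∎

We will use Lemma 2 in the following form.

**Criterion.** Let $u$ be a weak solution in $B\times I$, and suppose that
$$\lambda^3|\{x\in B:|u(x,t)|>\lambda\}|\le\varepsilon_0^3\qquad\text{for a.e. }t\in I\text{ and all }\lambda\ge\Lambda.\tag{9}$$
If $\Lambda^3|B_r|\le\varepsilon_0^3$ and $Q_r(z)\subset B\times I$, then $\|u\mathbf 1_{Q_r(z)}\|_{X_3}\le\varepsilon_0$. Hence $|u|\le C/r$ on $Q_{r/4}(z)$.

The next lemma uses the subcriticality of $L^2$, as Zhan [Z] does.

**Lemma 3.** There is $\varepsilon_1>0$ with the following property. Let $u,U\in X_3$ be mild solutions on $[0,T]$ with the same initial value, both bounded on $\mathbb R^3\times[s,T]$ for every $s>0$. If $U=U_1+U_2$ with $\|U_1\|_{X_3}\le\varepsilon_1$ and $U_2\in L^\infty$, then $u=U$.

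*Proof.* Put $z=u-U=\mathcal KG$, where $G=u\otimes u-U\otimes U$. Estimate (3) with $r=\sqrt t$ gives $\|z(t)\|_{3/2,\infty}\le Ct^{1/2}$. Interpolation with $L^{3,\infty}$ gives $\|z(t)\|_2\le Ct^{1/4}$.

On $[s,T]$ we therefore have $G\in L^\infty_tL^2$. By linear theory, $z\in C_tL^2\cap L^2_tH^1$ there, and
$$\tfrac12\tfrac d{dt}\|z\|_2^2+\|\nabla z\|_2^2=\int U\cdot(z\cdot\nabla)z\le C\varepsilon_1\|\nabla z\|_2^2+\|U_2\|_\infty\|z\|_2\|\nabla z\|_2 .$$
Here we used $\|z\|_{L^{6,2}}\le C\|\nabla z\|_2$. If $C\varepsilon_1\le1/2$, Gronwall's inequality gives $\|z(t)\|_2\le C\|z(s)\|_2$ with $C$ independent of $s$. Let $s\to0$. ∎

### 2.3. A Liouville theorem for weak solutions

**Proposition 4.** If $3\le q<\infty$, every weak solution $v\in L^\infty(-\infty,0;L^{3,q}(\mathbb R^3))$ is zero.

*Proof.* Call such solutions *ancient*, and put
$$\Phi(f)=\int_0^\infty\big(\lambda^3d_f(\lambda)\big)^{q/3}\frac{d\lambda}\lambda .$$
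This is a constant multiple of $\|f\|_{L^{3,q}}^q$. It is scale invariant, and $\|f\|_{3,\infty}^q\le q\Phi(f)$. If $f_n\to f$ in $L^2_{\rm loc}$, then
$$d_f(\lambda)\le\liminf_n d_{f_n}(\lambda)\quad\text{for all }\lambda>0,\tag{10}$$
so $\Phi$ is lower semicontinuous.

By (7), an ancient solution satisfies $v=\mathcal K(v\otimes v)$. It is therefore mild, and by Lemma 1 we may take it continuous from $(-\infty,0]$ to $L^2_{\rm loc}$. By (4), $\|v\|_{X_3}\le C\|v\|_{X_3}^2$. So every nonzero ancient solution has $\|v\|_{X_3}\ge1/C$.

Suppose that nonzero ancient solutions exist. Let $m$ be the infimum of $\sup_{t\le0}\Phi(v(t))$ over all of them.

*Step 1: the infimum is attained.* Let $(v_n)$ be a minimizing sequence. The lower bound on $\|v_n\|_{X_3}$ gives $t_n\le0$ and $\lambda_n>0$ with $\inf_n\lambda_n^3d_{v_n(t_n)}(\lambda_n)>0$. Apply Lemma 1(b). Equation (1) passes to the limit, so we obtain an ancient solution $v$ with
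$$v(0)\ne0,\qquad\sup_{t\le0}\Phi(v(t))=m .$$

*Step 2: if $v(t_0)\ne0$, then $v$ is bounded on $\mathbb R^3\times I$ for some neighbourhood $I$ of $t_0$ in $(-\infty,0]$.* Suppose not. By the Criterion, there are $t_n\le0$ with $t_n\to t_0$, and $\lambda_n\to\infty$, such that $\lambda_n^3d_{v(t_n)}(\lambda_n)>\varepsilon_0^3$. By Lemma 1(b), rescalings $v_n'$ of $v$ of the form (5) converge to a nonzero ancient solution $v'$.

Fix $t\le0$ and put $f_n=v(t_n+t/\lambda_n^2)$. Then $f_n\to v(t_0)$ and $v_n'(t)\to v'(t)$ in $L^2_{\rm loc}$. Split the integral $\Phi(f_n)$ at $\sqrt{\lambda_n}$ and rescale the upper part:
$$m\ge\Phi(f_n)=\int_0^{\sqrt{\lambda_n}}\big(\lambda^3d_{f_n}(\lambda)\big)^{q/3}\frac{d\lambda}\lambda+\int_{1/\sqrt{\lambda_n}}^\infty\big(\mu^3d_{v_n'(t)}(\mu)\big)^{q/3}\frac{d\mu}\mu .$$
By (10) and Fatou's lemma, $m\ge\Phi(v(t_0))+\Phi(v'(t))$. Hence
$$\sup_{t\le0}\Phi(v'(t))\le m-\Phi(v(t_0))<m,$$
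which contradicts the definition of $m$.

*Step 3: $v(t)\ne0$ for all $t\le0$.* Otherwise, by continuity, there is a largest $t_1<0$ with $v(t_1)=0$. By Step 2, $v$ is bounded on $\mathbb R^3\times[s,0]$ for every $s>t_1$. Lemma 3 with $U=0$ gives $v(0)=0$, a contradiction.

*Step 4.* By Steps 2 and 3, $v$ is bounded on every $\mathbb R^3\times[-T,0]$. Since $C_c^\infty$ is dense in the scale-invariant space $L^{3,q}$, we have $\lambda v(\lambda\,\cdot,0)\to0$ in distributions. Theorem AB gives $v=0$, a contradiction. ∎

### 2.4. Proof of Theorem A

**Part 1.** By the Criterion, it suffices to prove (9) on $Q_{1/2}$ with some $\Lambda=\Lambda(M,q)$.

Suppose no such $\Lambda$ exists. Then there are solutions $u_n$ as in the statement, numbers $\lambda_n\to\infty$ and times $t_n\in(-1/4,0)$ such that
$$A_n=\{x\in B_{1/2}:|u_n(x,t_n)|>2\lambda_n\}\quad\text{satisfies}\quad 8\lambda_n^3|A_n|>\varepsilon_0^3 .$$
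Write $u_n=y_n+h_n$ as in (8), so that $|h_n|\le C(M,q)$ a.e. on $Q_{3/4}$. Since (9) fails on a set of times of positive measure, we can choose $t_n$ so that this bound holds at time $t_n$. Then $|y_n(t_n)|>\lambda_n$ a.e. on $A_n$ for large $n$.

Lemma 1(b) gives $x_n\in B_{1/2}$ and a limit $v$ of the rescaled $y_n$. This limit is continuous in time and has $v(0)\ne0$. The rescaled cylinders $Q_{3/4}$ eventually contain every compact subset of $\mathbb R^3\times(-\infty,0]$, and the rescaled $h_n$ tend to zero uniformly on them. So the rescaled $u_n$ also converge to $v$.

Thus $v$ is a nonzero weak solution on $\mathbb R^3\times(-\infty,0)$. By (10), it lies in $L^\infty_tL^{3,q}$. This contradicts Proposition 4.

**Part 2.** The bound on $\|u(t)\|_\infty$ follows from Part 1 by scaling. Put $H=e^{t\Delta}u_0$. The field $(u-H)\mathbf 1_{t>0}-\mathcal K(u\otimes u)$ lies in $X_3$ and solves the linear equation on $\mathbb R^3\times(-\infty,T)$. By (7), it vanishes. So $u$ is mild and continuous into $L^2_{\rm loc}$, and $u(t)\in L^{3,q}$ for every $t$. We can restart at any time, so it suffices to prove uniqueness on a short interval $[0,T_0]$.

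Given $\delta>0$, write $u_0=\alpha+\beta$ with $\|\alpha\|_{3,\infty}\le\delta$ and $\beta\in L^\infty$. By (2) and (4), on $(0,T_0)$ we have
$$\|\mathcal K(H\otimes z)\|_{X_3}+\|\mathcal K(z\otimes H)\|_{X_3}\le C(\delta+\sqrt{T_0}\,\|\beta\|_\infty)\|z\|_{X_3}.$$
Fix a small $\eta>0$. If $\delta$ and then $T_0$ are small enough, the map $y\mapsto\mathcal K((H+y)\otimes(H+y))$ is a contraction of the ball of radius $\eta$ in $X_3$. Its fixed point gives a mild solution
$$U=H+y=U_1+U_2,\qquad U_1=e^{t\Delta}\alpha+y,\quad U_2=e^{t\Delta}\beta .$$
We can arrange that $\|U_1\|_{X_3}\le\min(\varepsilon_1,\varepsilon_0/2)$. By the Criterion, $U$ is bounded away from $t=0$. Lemma 3 gives $u=U$ on $[0,T_0]$, and $U$ does not depend on $u$.

**Part 3.** Kato's solution exists in $C([0,T_0];L^3)\cap L^5_{x,t}$ for some $T_0>0$; see [K, DD]. By Part 2, it equals $u$ there. For $t\ge T_0/2$, $u$ is a mild solution bounded in $L^3\cap L^\infty$. So on that interval it lies in $L^5_{x,t}$ and is continuous into $L^3$. ∎

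## 3. Dimension two

Let $\mathcal S$ be the space of symmetric trace-free $2\times2$ matrices, with the Euclidean norm $|A|^2=A:A$. Put
$$S(w)=w\otimes w-\tfrac12|w|^2I,\qquad L=\partial_t-\Delta,\qquad\mathcal D=-\mathbb P\operatorname{div},\qquad\mathcal Y=C_c^\infty(\Omega\times J;\mathcal S).$$
For time-dependent functions, $\|f\|_p$ means $\sup_{t\in J}\|f(t)\|_{L^p}$.

We look for a solution as a limit of fields $U+\mathcal DY$ with $Y\in\mathcal Y$. The *defect* of $Y$ is
$$R[Y]=LY-S(U+\mathcal DY)+S(U)\in C_c(J;L^1(\Omega;\mathcal S)).\tag{11}$$
Our aim is to make the defect tend to zero in $\|\cdot\|_1$.

### 3.1. The flow driven by a moving stress

In this subsection we work on $\mathbb T^2$, with frequencies $k\in2\pi\mathbb Z^2$. Fix $e=(1,\sqrt2)/\sqrt3$. Since $|a^2-2b^2|\ge1$ for integers $(a,b)\ne(0,0)$,
$$|e\cdot k|\ge c/|k|\qquad(k\ne0).\tag{12}$$
For $N\ge1$ and a trigonometric polynomial $f$ with zero mean, put
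$$T_Nf(x)=\int_0^\infty(e^{\tau\Delta}f)(x+N\tau e)\,d\tau=\sum_{k\ne0}\frac{\hat f(k)}{|k|^2-iN\,e\cdot k}\,e^{ik\cdot x}.$$
Then $L\big[(T_Nf)(x-Nte)\big]=f(x-Nte)$.

**Lemma 5.** Suppose $f$ has zero mean and spectrum in $\{|k|\le2N\}$. For $8/5\le p\le8/3$,
$$\|\nabla T_Nf\|_p+N^{1/4}\|T_Nf\|_p\le CN^{1-2/p}\|f\|_1 .$$

*Proof.* Let $\|f\|_1=1$ and $Z=T_Nf$. For dyadic $1\le K\le4N$, let $P_K$ be the smooth Littlewood–Paley projection to $K/2\le|k|\le2K$.

Split the integral defining $Z$ at $\tau=K^{-2}$. In the old part, put derivatives on the heat kernel by writing $P_Ke^{\tau\Delta}=(P_K\Delta^{-2})(\Delta^2e^{\tau\Delta})$. This gives
$$\|\nabla P_KZ\|_1\le C\int_0^{K^{-2}}K\,d\tau+C\int_{K^{-2}}^\infty K^{-3}\tau^{-2}d\tau\le CK^{-1}.$$

By (12), the numbers $e\cdot k$ with $|k|\le2K$, including $k=0$, are $c/K$-separated. Since $|\hat f(k)|\le1$,
$$\|\nabla P_KZ\|_2^2\le C\sum_{j\ge1}\frac{K^2}{K^4+(Nj/K)^2}\le C\int_0^\infty\frac{K^2\,dj}{K^4+(Nj/K)^2}\le\frac{CK}N .\tag{13}$$
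For $8/5\le p\le2$, interpolation gives
$$\|\nabla P_KZ\|_p\le CN^{1-2/p}(K/N)^{2-3/p}.$$
The last exponent is at least $1/8$, so we can sum over $K$. Also, (13) gives $\|Z\|_p\le\|Z\|_2\le CN^{-1/2}$. This proves the lemma for $p\le2$. For $p>2$, apply Bernstein's inequality to the case $p=2$. ∎

Fix a radial Schwartz function $\varphi\ge0$ on $\mathbb R^2$ with $\int\varphi=1$ and $\hat\varphi$ supported in the unit ball. Let
$$\varphi_N(x)=\sum_{j\in\mathbb Z^2}N^2\varphi(N(x+j))=\sum_k\hat\varphi(k/N)e^{ik\cdot x}.$$
This is a probability density on $\mathbb T^2$. With the unit matrix $E=(e\otimes e-e^\perp\otimes e^\perp)/\sqrt2\in\mathcal S$, define
$$Z_1=T_N\big((\varphi_N-1)E\big),\qquad W_1=\mathcal DZ_1,\qquad G_N=\int_{\mathbb T^2}S(W_1),$$
$$Z_2=T_N\big(S(W_1)-\varphi_NG_N\big),\qquad W_2=\mathcal DZ_2 .$$
Lemma 5 and the $L^p$ boundedness of $\mathbb P$ give $\|W_1\|_2\le C$. So $|G_N|\le C$, and Lemma 5 applies to $Z_2$ as well. For $i=1,2$ and $8/5\le p\le8/3$, we obtain
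$$\|W_i\|_p+\|\nabla Z_i\|_p+N^{1/4}\|Z_i\|_p\le CN^{1-2/p}.\tag{14}$$

The motion of the source makes $W_1$ anisotropic, as the next lemma shows. This is the source of the gain at each step.

**Lemma 6.** There is $\kappa>0$ such that $E:G_N\ge\kappa$ for all large $N$.

*Proof.* Write $n=\xi^\perp/|\xi|$, so that the symbol of $\mathbb P$ is $n\otimes n$. Parseval's identity gives
$$E:G_N=N^{-2}\sum_{k\ne0}g(k/N),\qquad g(\xi)=\frac{(n\cdot En)(n\cdot E\xi)^2\,\hat\varphi(\xi)^2}{|\xi|^4+(e\cdot\xi)^2}.$$
For $\xi=r(\cos\theta\,e+\sin\theta\,e^\perp)$, we have $n\cdot En=-\cos2\theta/\sqrt2$ and $n\cdot E\xi=-r\sin2\theta/\sqrt2$. Hence
$$g(\xi)=-\frac{\cos2\theta\,\sin^22\theta}{2\sqrt2\,(r^2+\cos^2\theta)}\,\hat\varphi(\xi)^2 .$$
This function is bounded, because $\sin^22\theta\le4\cos^2\theta$. It is compactly supported and continuous away from $0$. So the Riemann sums converge: $E:G_N\to(2\pi)^{-2}\int g$. Averaging the values at $\theta$ and $\theta+\pi/2$ gives
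$$\int g=\frac1{4\sqrt2}\int\frac{\cos^22\theta\,\sin^22\theta}{(r^2+\cos^2\theta)(r^2+\sin^2\theta)}\,\hat\varphi(\xi)^2\,d\xi>0 .\qquad∎$$

### 3.2. One step of the iteration

**Proposition 7.** There are constants $c,C,s_*>0$, with $cs_*\le1$, such that the following holds. Let $0<s\le s_*$ and $\epsilon>0$, and let $R\in C_c(J;L^1(\Omega;\mathcal S))$ satisfy $\|R\|_1\le s$. Then there is $Z^0\in\mathcal Y$, and for every sufficiently large $\lambda$ there is $Z^\lambda\in\mathcal Y$, such that
$$\|\mathcal DZ^0\|_p\le\epsilon,\qquad\|\mathcal DZ^\lambda\|_p\le Cs\lambda^{1-2/p}\qquad(8/5\le p\le8/3),\tag{15}$$
$$\|R+L(Z^0+Z^\lambda)-S(\mathcal DZ^\lambda)\|_1\le s-cs^2+\epsilon .\tag{16}$$

*Proof.* The plan is to arrange that the defect occupies a single square at each time, and then to concentrate it in a moving bump inside that square.

*Step 1: atoms.* An *atom* is a function $F=\ell^{-2}\chi(x)\,OEO^T$. Here $O$ is a rotation, $0<\ell\le1/2$, $0\le\chi\le1$, and $\chi\in C_c^\infty(\Sigma)$ for a square $\Sigma=x_0+\ell\,O(0,1)^2$. Such a square also embeds in $\mathbb T^2$. The zero function is an atom.

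Convex combinations of atoms are dense in the unit ball of $L^1(\Omega;\mathcal S)$. Indeed, every unit matrix in $\mathcal S$ has the form $OEO^T$. A simple function in the unit ball is therefore a convex combination of $0$ and functions $\rho(x)OEO^T$, with $\rho$ a probability density. Each $\rho$ is an $L^1$ limit of convex combinations of normalized indicators of small squares with orientation $O$. Finally, these indicators can be approximated by smooth cutoffs.

Using uniform continuity and a partition of unity in time, we find finitely many atoms $F_m$ and functions $\theta_m\in C_c^\infty(J)$ with
$$\theta_m\ge0,\qquad\sum_m\theta_m\le1,\qquad\Big\|R-s\sum_m\theta_m(t)F_m(x)\Big\|_1\le\epsilon/3 .$$

*Step 2: one atom at a time.* Divide the time axis into intervals of length $1/j$. In each such interval $I$, choose disjoint open subintervals $I_m$ of lengths $\int_I\theta_m$. Choose $\eta_m\in C_c^\infty(\bigcup_II_m)$ with $0\le\eta_m\le1$, within $1/j$ in $L^1$ of the indicator of $\bigcup_II_m$. The functions $\eta_m$ have disjoint supports, and
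$$\gamma_m(t)=\int_{-\infty}^t(\eta_m-\theta_m)\quad\text{satisfies}\quad|\gamma_m|\le2/j .$$
Fix $\zeta\in C_c^\infty(J)$ equal to $1$ near the supports of all $\theta_m$. For large $j$, it also equals $1$ on the supports of all $\eta_m$. Put $Z^0=s\zeta\sum_m\gamma_mF_m$. Then
$$\|\mathcal DZ^0\|_p=O(1/j),\qquad\Big\|LZ^0-s\sum_m(\eta_m-\theta_m)F_m\Big\|_1=O(1/j).$$
Fix $j$ so large that the first bound in (15) holds and
$$\Big\|R+LZ^0-s\sum_m\eta_mF_m\Big\|_1\le2\epsilon/3 .\tag{17}$$

We will take $Z^\lambda$ to be a sum of one term for each $m$, supported in time in $\operatorname{supp}\eta_m$. These supports are disjoint and $\mathcal D$ acts only in space, so the terms do not interact. It suffices to treat one $m$, and we drop the index.

*Step 3: the moving bump.* Write $s\eta F=\sigma\ell^{-2}\tilde E$, where $\tilde E=OEO^T$ and $\sigma=s\,\eta(t)\chi(x)\in[0,s]$. Put $N=\lambda\ell$ and $y=O^T(x-x_0)/\ell-Nte/\ell^2$. On $\Sigma\times J$ define
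$$\tilde Z_i=OZ_i(y)O^T,\qquad\tilde W_i=\ell^{-1}OW_i(y),\qquad\tilde\varphi=\ell^{-2}\varphi_N(y),\qquad\tilde G=OG_NO^T .$$
Then $\int_\Sigma\tilde\varphi\,dx=1$ for every $t$, and
$$L\tilde Z_1=(\tilde\varphi-\ell^{-2})\tilde E,\qquad L\tilde Z_2=S(\tilde W_1)-\tilde\varphi\,\tilde G,\tag{18}$$
$$\operatorname{div}\tilde W_i=0,\qquad\operatorname{curl}(\tilde W_i+\operatorname{div}\tilde Z_i)=0 .\tag{19}$$
Below, $o(\cdot)$ refers to $\lambda\to\infty$ with everything else fixed, and is uniform in $t$. By (14), with norms taken over $\Sigma$,
$$\|\tilde W_i\|_p+\|\nabla\tilde Z_i\|_p\le C\lambda^{1-2/p},\qquad\|\tilde Z_i\|_p=o(\lambda^{1-2/p}).\tag{20}$$
The constant $C$ does not depend on the atom, because $\ell^{2/p-1}N^{1-2/p}=\lambda^{1-2/p}$.

Define
$$Z^\lambda=\sigma\tilde Z_1+\sigma^2\tilde Z_2 .$$
Since $\|\mathcal DZ^\lambda\|_p\le C\|\nabla Z^\lambda\|_p$, the second bound in (15) follows from (20) for large $\lambda$, provided $s_*\le1$.

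By (20) with $p=8/5$, the terms of $LZ^\lambda$ in which a derivative falls on $\sigma$ or $\sigma^2$ are $o(1)$ in $L^1$. So (18) gives
$$\sigma\ell^{-2}\tilde E+LZ^\lambda=\tilde\varphi\,(\sigma\tilde E-\sigma^2\tilde G)+\sigma^2S(\tilde W_1)+o(1)\quad\text{in }L^1 .\tag{21}$$

Next put $r_i=\mathcal D(\sigma^i\tilde Z_i)-\sigma^i\tilde W_i$. By (20), $\|r_i\|_{8/5}=o(1)$. By (19), the highest-order terms cancel in $\operatorname{div}r_i$ and $\operatorname{curl}r_i$. What remains is linear in $\tilde W_i$, $\nabla\tilde Z_i$ and $\tilde Z_i$, with fixed smooth coefficients supported in $\Sigma$. So $\operatorname{div}r_i$ and $\operatorname{curl}r_i$ are also $o(1)$ in $L^{8/5}$. The Calderón–Zygmund estimate gives $r_i=o(1)$ in $W^{1,8/5}(\Omega)$, and hence in $L^2(\Omega)$. Thus
$$\mathcal DZ^\lambda=\sigma\tilde W_1+\sigma^2\tilde W_2+o(1)\quad\text{in }L^2 .$$
Since $\|\tilde W_i\|_2\le C$, it follows that
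$$\|S(\mathcal DZ^\lambda)-\sigma^2S(\tilde W_1)\|_1\le Cs^3+o(1).\tag{22}$$

Finally, suppose $2\kappa s_*\le1$. By Lemma 6, for large $\lambda$ we have pointwise
$$|\sigma\tilde E-\sigma^2\tilde G|=\sigma\big(1-2\sigma E:G_N+\sigma^2|G_N|^2\big)^{1/2}\le\sigma-\kappa\sigma^2+C\sigma^3\le s-\kappa s^2+Cs^3 .$$
Recall that $\tilde\varphi$ is a probability density on $\Sigma$ at each time. So (21) and (22) give
$$\|\sigma\ell^{-2}\tilde E+LZ^\lambda-S(\mathcal DZ^\lambda)\|_1\le s-\kappa s^2+C's^3+o(1),$$
with an absolute constant $C'$. Take $c=\kappa/2$ and $s_*\le\kappa/(2C')$. Together with (17), this proves (16). ∎

### 3.3. Proof of Theorem B

Recall that $U\in C([0,\infty);L^2)$ is a weak and mild solution, and that it is bounded on $\Omega\times J$. In particular $\|U\|_{8/3}<\infty$.

*Starting point.* The field $Y=(-\Delta)^{-1}(\nabla V+\nabla V^T)$ is $\mathcal S$-valued and satisfies $\mathcal DY=V$. On $\mathbb T^2$, take $Y_0=Y$. On $\mathbb R^2$, we have $Y=O(|x|^{-1})$ and $\nabla Y=O(|x|^{-2})$, and we obtain $Y_0$ by cutting off $Y$ at a large radius. In both cases $Y_0\in\mathcal Y$ and $\|\mathcal DY_0-V\|_{8/5}\le\varepsilon/2$.

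Choose $s_0>\|R[Y_0]\|_1$, and define
$$\delta_n=\min(s_n,s_*),\qquad s_{n+1}=s_n-\tfrac c2\delta_n^2>0 .$$
After finitely many steps $s_n\le s_*$, and from then on $1/s_{n+1}\ge1/s_n+c/2$. Hence $\delta_n\le s_n=O(1/n)$.

*Induction.* Suppose $Y_n\in\mathcal Y$, and $R_n=R[Y_n]$ satisfies $\|R_n\|_1\le s_n$. Apply Proposition 7 to $(\delta_n/s_n)R_n$, with $s=\delta_n$. Put
$$Y_{n+1}=Y_n+Z^0+Z^\lambda,\qquad u_n=U+\mathcal DY_n,\qquad b_n=\mathcal DZ^0,\qquad w_n=\mathcal DZ^\lambda .$$
By (11),
$$\begin{aligned}R_{n+1}={}&\big[R_n+L(Z^0+Z^\lambda)-S(w_n)\big]-\big[S(u_n+b_n)-S(u_n)\big]\\&-\big[S(u_n+b_n+w_n)-S(u_n+b_n)-S(w_n)\big].\end{aligned}$$
In the norm $\|\cdot\|_1$, the three brackets are bounded respectively by
$$s_n-c\delta_n^2+\epsilon,\qquad C\epsilon(\|u_n\|_2+\epsilon),\qquad C\|u_n+b_n\|_{8/3}\|w_n\|_{8/5}=O(\lambda^{-1/4}).$$
Choose $\epsilon$ small. Then choose $\lambda=4^{j_n}$ with a large integer $j_n$, greater than all previous ones. We obtain $\|R_{n+1}\|_1\le s_{n+1}$ and
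$$\|b_n\|_{8/5}+\|b_n\|_{8/3}+\|w_n\|_{8/5}\le2^{-n-2}\varepsilon,\tag{23}$$
$$2^{j_n/2}\|w_n\|_{8/5}+2^{-j_n/2}\|w_n\|_{8/3}\le C\delta_n .\tag{24}$$

*Convergence.* We have $(L^{8/5},L^{8/3})_{1/2,q}=L^{2,q}$. The discrete $J$-method of real interpolation [BL, Chapters 3 and 5] therefore gives
$$\Big\|\sum_{j}f_j\Big\|_{L^{2,q}}\le C_q\Big(\sum_j\big(2^{j/2}\|f_j\|_{L^{8/5}}+2^{-j/2}\|f_j\|_{L^{8/3}}\big)^q\Big)^{1/q}.$$
The integers $j_n$ are distinct, so (24) implies
$$\sup_t\Big\|\sum_{n=n_1}^{n_2}w_n(t)\Big\|_{L^{2,q}}\le C_q\Big(\sum_{n\ge n_1}\delta_n^q\Big)^{1/q}.$$
For every $q>1$, this tends to zero as $n_1\to\infty$, because $\delta_n=O(1/n)$. By (23), $\sum b_n$ converges absolutely in the same spaces.

Hence $v_n=\mathcal DY_n$ converges in $L^{2,q}$, uniformly in time, for every $q>1$. The limit $v$ is continuous into each of these spaces, including $L^2=L^{2,2}$, and it vanishes for $t\notin J$. By (23), $\|v-V\|_{8/5}\le\varepsilon$.

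*The equation.* Apply $\mathcal D$ to (11). Since $\mathcal D$ annihilates scalar multiples of $I$,
$$Lv_n=-\mathbb P\operatorname{div}\big(u_n\otimes u_n-U\otimes U+R_n\big),\qquad v_n(0)=0 .$$
Put $u=U+v$. The tensor in parentheses converges to $u\otimes u-U\otimes U$ in $L^\infty_tL^1_x$. Testing against divergence-free $\phi$ and adding the equation for $U$ shows that $u$ is a weak solution with initial value $u_0$.

The operator $e^{\tau\Delta}\mathbb P\operatorname{div}$ has norm at most $C\tau^{-1/2}$ on $L^1(\Omega)$. So Duhamel's formula for $v_n$ also passes to the limit, and $u$ is mild. ∎
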